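\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LP}{\mathbb{P}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Spontaneous breaking of helical symmetry for the\\ 3D Navier-Stokes equations with weak-$L^1$ vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unforced Navier-Stokes equations on $\R^2\times\T$ can break helical symmetry. We construct helical data, smooth away from the axis and with velocity in weak $L^2$, that generate exactly one helical solution and infinitely many non-helical ones in the same Kato class. All these solutions are global and smooth for positive times, and their differences belong to the energy space. This cannot happen for helical data with $L^2$ velocity or $L^1$ vorticity. The helical solution is linearly stable under three-dimensional perturbations. The other solutions are sustained by transient amplification and a quadratic transfer between scales.
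\end{abstract}

\section{Introduction}

We study the incompressible Navier-Stokes equations without force,
\begin{equation}\label{eq:NS}
\pa_tu+u\cdot\na u-\Delta u+\na p=0,\qquad \na\cdot u=0,\qquad u|_{t=0}=u_0,
\end{equation}
for $x=(x_h,x_3)\in\R^2\times\T$, where $\T=\R/2\pi\Z$. Solutions are understood in the mild sense,
\begin{equation}\label{eq:mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\LP\na\cdot(u\otimes u)(s)\,ds,
\end{equation}
and $\omega=\na\wedge u$ is the vorticity.

A flow is helical if it is invariant under screw motions about the vertical axis (see Definition \ref{def:helical}). Such flows have vortex stretching, and yet they have a global theory for large data. For finite energy this goes back to Mahalov, Titi and Leibovich \cite{MTL}; see \cite{JLNN} for $\R^2\times\T$. Gancedo and Hidalgo-Torn\'e obtained global solutions for a helical vortex filament \cite{GH23}, and recently proved global well-posedness for every helical $\omega_0\in L^1$ \cite{GH}. Their uniqueness class consists of the helical solutions with $t^{1/4}\|\omega(t)\|_{L^{4/3}}\to0$ as $t\to0^+$.

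Well-posedness among symmetric flows settles the three-dimensional Cauchy problem only if the symmetry cannot be lost. Bardos, Lopes Filho, Niu, Nussenzveig Lopes and Titi \cite{BLNNT} showed that it cannot be lost for finite energy: Leray-Hopf solutions in a pipe with helical or two-dimensional $L^2$ data stay symmetric. A similar statement holds for $L^1$ vorticity (Remark \ref{rem:sharp}). On the other hand, uniqueness is now known to fail for general critical data. The program of Jia and \v Sver\'ak \cite{JS}, based on linearly unstable self-similar solutions, was carried out with a force in \cite{ABC} and, with computer assistance, without force in \cite{HWY,CIJP}. Non-unique Leray-Hopf solutions are also obtained by a viscous cascade in \cite{HQSZ}. These examples are singular at a point, and by the argument of \cite{BLNNT} they have no helical counterpart of finite energy. Non-uniqueness for data in $BMO^{-1}$ is proved in \cite{CP}. In \cite{CDP} a second solution branches off any smooth one, with an energy that becomes infinite at the branching time.

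In this paper we show that helical symmetry can be lost at the endpoint of the helical theory, through a perturbation of finite energy, even when the helical problem is globally well posed. Let $r=|x_h|$ and let $\h=(-x_2,x_1,1)$ be the generator of the screw motions. We consider data
\begin{equation}\label{eq:data}
u_0=f\h+u_{\rm reg},\qquad |\na^jf(x)|\le C_{j,N}\,r^{-1-j}(1+r)^{-N}\quad\text{for all }j,N\geq0,
\end{equation}
where $f$ is a helical function, and $u_{\rm reg}\in\bigcap_kH^k$ is helical and divergence free. The singular part $f\h$ is a jet concentrated near the axis. It belongs to $L^{2,\infty}$ and to every $L^p$ with $p<2$. Its vorticity is $O(r^{-2})$ off the axis, so it is in weak $L^1$ there and misses $L^1$ by at most a logarithm. For these data, the analogue of the uniqueness class of \cite{GH} is
\begin{equation}\label{eq:class}
u\in C((0,\infty);L^4),\qquad t^{1/4}\|u(t)-e^{t\Delta}u_0\|_{L^4}\to0\quad\text{as }t\to0^+.
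\end{equation}

\begin{thm}[Well-posedness in the helical class]\label{thm:wp}
For every $u_0$ as in \eqref{eq:data}, there is a unique helical solution $U$ to \eqref{eq:mild} in the class \eqref{eq:class}. It belongs to $C((0,\infty);H^k)$ for every $k$.
\end{thm}

Our main result is that the word ``helical'' cannot be removed from this statement.

\begin{thm}[Symmetry breaking]\label{thm:main}
Let $u_{\rm reg}$ be as above, $1\le p<2$ and $\eps>0$. There is a helical function $f$ as in \eqref{eq:data}, with $\|f\h\|_{L^p}\le\eps$, such that \eqref{eq:mild} has infinitely many solutions $u\in\bigcap_kC((0,\infty);H^k)$ in the class \eqref{eq:class} for which $u(t)$ is not helical at any $t>0$. For $0<t\le1$ they satisfy
\begin{equation}\label{eq:bounds}
\begin{gathered}
\|u-U\|_{L^2}\lesssim t^{\frac14},\qquad \|\na(u-U)\|_{L^2}\lesssim t^{-\frac14},\qquad \|u-U\|_{L^\infty}\le\eps t^{-\frac12},\\
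\|\omega(t)-e^{t\Delta}\omega_0\|_{L^{4/3}}\lesssim1.
\end{gathered}
\end{equation}
Moreover, $U$ is linearly stable: every solution $v$ of the equations linearized at $U$, helical or not, satisfies
\begin{equation}\label{eq:linstab}
\|v(t)\|_{L^2}\lesssim (t/s)^{\frac18}\|v(s)\|_{L^2},\qquad 0<s\le t\le1.
\end{equation}
\end{thm}

In particular, symmetry-breaking data lie arbitrarily close, in any $L^p$ with $p<2$, to every smooth helical datum. By \eqref{eq:bounds}, $u-U$ belongs to $L^\infty_tL^2_x\cap L^2_t\dot H^1_x$ and starts with zero energy, so all its energy is drawn from the helical flow. By \eqref{eq:linstab}, the scale-invariant norm $t^{-1/4}\|v\|_{L^2}$ decays for the linearized equations. They have no nonzero solution that obeys the first bound in \eqref{eq:bounds}. To our knowledge, this is the first example in which helical symmetry is broken by a perturbation in the energy class.

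\begin{rem}\label{rem:sharp}
Weak $L^1$ cannot be replaced by $L^1$. If $U$ is the solution of \cite{GH}, then $t\|\na U\|_{L^\infty}\to0$ by \cite[Lemma 2.7 and Theorem 3.5]{GH}. The energy estimate for $u-U$ then shows that a smooth solution with $\|u-U\|_{L^2}\lesssim t^{1/4}$ equals $U$. We do not decide the intermediate case of vortex filaments with large circulation; see \cite{BGH,BG} for that problem.
\end{rem}

\begin{rem}
The proof also applies with $e_3$ in place of $\h$ and $u_{\rm reg}=0$. It gives a parallel flow $u_0=f(x_h)e_3$, $|f|\lesssim 1/r$, which generates three-dimensional solutions besides $U=e^{t\Delta}u_0$.
\end{rem}

The datum is a sum of localized Kolmogorov flows at scales $\Lambda^{-n}$, all with the same large Reynolds number $\mu$. Each one amplifies disturbances at its own scale by a factor $A=e^{\sigma\mu}$, and then diffuses away. The linearized flow conserves the axial wave number, so these gains do not accumulate. However, the Reynolds stress of the amplified wave packet looks like a point source from the next scale, and a point source excites every wave number. If $Q_n$ is the strength of the source at the $n$-th scale, we obtain roughly
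$$|Q_{n-1}|=\Lambda^{-3}A^2|Q_n|^2.$$
We find an orbit near the nonzero fixed point by shooting. The main difficulty is the lower bound in this relation, because an isotropic stress is absorbed by the pressure. We obtain it from Squire's transformation \cite{Sq}, which forces the fastest waves to be planar.

The loop of transient growth and nonlinear feedback is the heuristic for subcritical transition proposed in \cite{TTRD}. The generation of one scale by the stress of a much smaller one is the basis of \cite{CP,CDP}. A linear transfer between successive shear layers is used in \cite{LT} for the primitive equations. The role of the anisotropy of $\int u\otimes u$ goes back to \cite{DS}, and the instability of the Kolmogorov flow to \cite{MS}.

The paper has the following structure. Section \ref{sec:prelim} collects general estimates for the linearized equations. Theorem \ref{thm:wp} is proved in Section \ref{sec:wp}. Section \ref{sec:kolm} treats the Kolmogorov flow, and Section \ref{sec:step} the passage from one scale to the next. Theorem \ref{thm:main} is proved in Section \ref{sec:break}. The Appendix contains the proofs of two spectral facts.

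\subsection{Notation}
\begin{itemize}
\item $\LP$ is the Leray projector, $(\na\cdot G)_j=\sum_i\pa_iG_{ij}$, and $D=\LP\na\cdot$. The symbol of $D$ is globally Lipschitz.
\item $u\odot v=u\otimes v+v\otimes u$, $v_h=(v_1,v_2)$ and $Jv=(-v_2,v_1,0)$. Thus $\h=Jx+e_3$.
\item $\|\cdot\|$ is the norm of $L^2$ or $\ell^2$, or the corresponding operator norm. The frequency variable is $\xi$, and $\delta$ is the Dirac mass at the origin.
\item On $\R^3$ we set $\|v\|_{H^a_w}=\|v\|_{H^a}+\|xv\|_{H^a}$ and $Y=H^2_w$, which is an algebra. $H^2_{ul}$ is the uniformly local Sobolev space.
\item $\mu$ is a large parameter, $t_1=\mu^{-2}$ and $t_2=\mu^5$. We write $X\lessapprox X'$ if $X\le C_\eta e^{\eta\mu}X'$ for every $\eta>0$ and all large $\mu$. The constants in $\lesssim$ are independent of $\mu$ in Sections \ref{sec:prelim}, \ref{sec:kolm} and \ref{sec:step}.
\end{itemize}

\section{Preliminary analysis}\label{sec:prelim}

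Let $\mathcal R_\theta$ be the rotation of angle $\theta$ about the $x_3$-axis.

\begin{defi}\label{def:helical}
A function $f$ is helical if $f(\mathcal R_\theta x+\theta e_3)=f(x)$ for all $\theta$. A vector field $u$ is helical if $u(\mathcal R_\theta x+\theta e_3)=\mathcal R_\theta u(x)$ for all $\theta$.
\end{defi}

Differentiation in $\theta$ gives $\h\cdot\na f=0$ and $\h\cdot\na u=Ju$. In particular, $f\h$ is divergence free. The $L^q(\R^2)$ norm of a helical function, vector or tensor $g$ does not depend on $x_3$. As in \cite[Lemma 2.8]{GH}, this gives
\begin{equation}\label{eq:heat}
\|\na^je^{t\Delta}g\|_{L^p}\lesssim t^{\frac1p-\frac1q-\frac j2}\|g\|_{L^q},\qquad 1\le q\le p<\infty.
\end{equation}

Given a bounded vector field $B(t,x)$ on $\R^3$ or $\R^2\times L\T$, we denote by $S_B(t,s)$ the propagator of
\begin{equation}\label{eq:lin}
\pa_tv=\Delta v-D(B\odot v).
\end{equation}
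We let it act on all vector fields, not only on the divergence-free ones. It satisfies
\begin{equation}\label{eq:energy}
\tfrac{d}{dt}\|v\|^2+\|\na v\|^2\le C\|B\|_{L^\infty}^2\|v\|^2.
\end{equation}
If $B$ does not depend on $x_3$, then $S_B$ preserves Fourier supports in $\xi_3$. Long axial waves grow slowly in a parallel flow.

\begin{lemma}\label{lem:long}
Let $B=b(t,x_h)e_3$. If $v$ is divergence free and has Fourier support in $|\xi_3|\le\epsilon\le1$, then
$$\|S_B(t,s)v\|\lesssim\epsilon^{-\frac12}\exp\Big(C_0\sqrt\epsilon\int_s^t\|b\|_{W^{1,\infty}}\Big)\|v\|.$$
\end{lemma}
\begin{proof}
The equation reads $\pa_tv+b\pa_3v+(v_h\cdot\na_h b)e_3+\na p=\Delta v$, with $-\Delta p=2\pa_3\na\cdot(bv)$. Hence $\|\na p\|\le2\epsilon\|b\|_{L^\infty}\|v\|$. Moreover,
$$\tfrac d{dt}\|v_h\|\le\|\na p\|,\qquad \tfrac d{dt}\|v_3\|\le\|\na b\|_{L^\infty}\|v_h\|+\|\na p\|.$$
We apply Gronwall's inequality to $\|v_h\|+\sqrt\epsilon\|v_3\|$.
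\end{proof}

Only exponential rates in $\mu$ will matter, and they do not depend on the norm.

\begin{defi}
Let $E$ be positive and nondecreasing. We say that $S_B$ is controlled by $E$ if, for $0\le s<t\le t_2$ and $-5\le a\le a'\le3$,
$$\|S_B(t,s)\|_{H^a\to H^{a'}}+\|S_B(t,s)\|_{H^a_w\to H^{a'}_w}\lessapprox(t-s)^{-\frac{a'-a}2}\frac{E(t)}{E(s)}.$$
\end{defi}

\begin{lemma}\label{lem:upgrade}
Let $\|B\|_{W^{k,\infty}(\R^3)}\lesssim_k\mu$ for all $k$. Assume that $\|S_B(t,s)v\|\lessapprox\frac{E(t)}{E(s)}\|v\|_{H^2}$ for divergence-free $v$ and $0\le s\le t\le t_2$. Then $S_B$ is controlled by $E$. If $B$ does not depend on $x_3$, the same is true within the class of fields with Fourier support in $|\xi_3|\le\epsilon$. The unweighted statements also hold on $\R^2\times L\T$.
\end{lemma}
\begin{proof}
For $t\le1$, the operator $e^{t\Delta}D$ has norm $O(t^{-1/2})$ on $H^a$ and on $H^a_w$. Since $\mu t_1^{1/2}=1$, Duhamel's formula gives the claimed bounds for $t-s\le2t_1$, first with $a'-a<1$ and then, by iteration, in general. For longer intervals we use this on $[s,s+t_1]$ and $[t-t_1,t]$. It remains to bound $S_B$ on $L^2$ and on $H^0_w$.

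For the first bound we may assume, by the same smoothing, that $v(s)\in H^3$. The gradient part of $v$ solves the heat equation. It enters the equation of $\LP v$ as a divergence-free source of size $\mu\|v(s)\|_{H^3}$ in $H^2$, so the assumption applies. For the second bound, $x_jv$ solves \eqref{eq:lin} with the source $-2\pa_jv-[x_j,D](B\odot v)$. The $H^{-1}$ norm of this source is $\lesssim\mu\|v\|$, and Duhamel's formula concludes the proof.
\end{proof}

The next lemma compares $B$ with its local models.

\begin{lemma}\label{lem:loc}
Let $R\geq1$, and let the domain be $\R^3$ or $\R^2\times L\T$ with $L\geq R$. Assume that for each point $y$ there is a bounded field $B_y$ with $|B-B_y|\le\epsilon$ on the ball of center $y$ and radius $R$. Then
$$\|S_B(t,s)\|\le\sup_y\|S_{B_y}(t,s)\|+C\Big(\epsilon+\frac{1+\|B\|_{L^\infty}}R\Big)\int_s^t\sup_y\|S_{B_y}(t,t')\|_{H^{-1}\to L^2}\|S_B(t',s)\|\,dt'.$$
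\end{lemma}
\begin{proof}
Let $\zeta_y=R^{-3/2}\zeta((x-y)/R)$, with $\zeta$ smooth, supported in the unit ball, and $\|\zeta\|=1$. Then $\int\|\zeta_yv\|^2dy=\|v\|^2$. If $v$ solves \eqref{eq:lin}, then $\zeta_yv$ solves the equation with background $B_y$ and source
$$[\zeta_y,\Delta]v-[\zeta_y,D](B\odot v)-D((B-B_y)\odot\zeta_yv).$$
The symbol of $D$ is Lipschitz, so Plancherel's identity in $(x,y)$ gives $\int\|[\zeta_y,D]G\|^2dy\lesssim R^{-2}\|G\|^2$. Thus the source is bounded in $L^2_yH^{-1}_x$ by $C(\epsilon+R^{-1}(1+\|B\|_{L^\infty}))\|v\|$. We take the $L^2_yL^2_x$ norm in Duhamel's formula.
\end{proof}

\section{Well-posedness in the helical class}\label{sec:wp}

Let $u_0$ be as in \eqref{eq:data}, and set $U^0=e^{t\Delta}u_0$ and $F=e^{t\Delta}f$. For $t\le1$, the Gaussian bounds give $|\na^jF|\lesssim(r+\sqrt t)^{-1-j}(1+r)^{-N}$. Since $\h$ is affine,
$$U^0=F\h+V,\qquad V=2tJ\na F+e^{t\Delta}u_{\rm reg}.$$
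In particular, $V$ and $FJx$ are bounded, and $\|F\|_{L^4}\lesssim t^{-1/4}$. By symmetry, $U^0\cdot\na U^0=FJU^0+V\cdot\na U^0$. Therefore
\begin{equation}\label{eq:residual}
\|\na^j(U^0\cdot\na U^0)\|_{L^p}\lesssim t^{-1+\frac1p-\frac j2},\qquad \tfrac43\le p\le2,\quad t\le1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Let $X_T$ be the space of helical fields $w\in C((0,T];L^4)$ with finite norm $\sup_tt^{1/4}\|w\|_{L^4}$. For $w=u-U^0$, equation \eqref{eq:mild} reads
$$w=w_0+\mathcal Aw+\mathcal N(w,w),$$
where the three terms are the Duhamel integrals of $-\LP(U^0\cdot\na U^0)$, $-D(U^0\odot w)$ and $-D(w\otimes w)$. By \eqref{eq:heat} and \eqref{eq:residual}, $\|w_0\|_{X_T}\lesssim T^{1/2}$, and $\mathcal N$ is bounded on $X_T$ uniformly in $T$.

The operator $\mathcal A$ is not small, but it is almost nilpotent. For helical, divergence-free $w$ we have
$$\na\cdot(F\h\odot w)=2FJw+(w\cdot\na F)\h.$$
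The last term is divergence free, because $w\cdot\na F$ is helical. Using $\pa_3(Fw_3)=-\na_h\cdot(w_3FJx)$, we obtain $D(U^0\odot w)=\na_h\cdot(Fw_h)e_3+\mathcal Mw$, where
$$\mathcal Mw=D(V\odot w)+2\LP(FJw)-FJw+\na\cdot(w\otimes FJx)-\na_h\cdot(w_3FJx)e_3.$$
Let $\mathcal A=\mathcal A_0+\mathcal A_1$ be the corresponding splitting. Both parts are defined on all of $X_T$. By \eqref{eq:heat}, their norms are $O(1)$ and $O(T^{1/2})$. Moreover $\mathcal A_0^2=0$, because $\mathcal A_0w$ is vertical and depends only on $w_h$.

Hence $\mathcal A^2$ has norm $O(T^{1/2})$ on divergence-free fields, and $(I-\mathcal A)^{-1}$ is bounded uniformly for small $T$. The contraction principle gives a solution with $\|w\|_{X_T}\lesssim T^{1/2}$, which is the only small one. This proves uniqueness in the class \eqref{eq:class} for short times. Afterwards uniqueness is classical, since $L^4$ is subcritical.

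Finally, $\|u\otimes u\|\lesssim t^{-1/2}$. Thus $u(t)\in L^2\cap L^4$ for $t>0$, and $u(t)\in H^k$ for all $k$ by parabolic smoothing. Helical $H^1$ data generate global strong solutions (see \cite{JLNN} or \cite[Proposition 4.2]{GH}), which completes the proof.
\end{proof}

\section{Amplification by a Kolmogorov flow}\label{sec:kolm}

In this section and the next we work on $\R^3$. Consider the decaying Kolmogorov flow
$$K_a=m(t)\sin(x_1+\varphi)e_3,\qquad m(t)=ae^{-t},\qquad 0\le a\le\mu,$$
and write $K=K_\mu$. The phase $\varphi$ is chosen below.

Equation \eqref{eq:lin} decouples over the fibers $\xi\in\kappa+\Z e_1$. On a fiber, we identify a function with the sequence of values of its Fourier transform. We write $\kappa'=(\kappa_2,\kappa_3)$. For divergence-free solutions the pressure satisfies $-\Delta p=2m\cos(x_1+\varphi)\pa_3v_1$. Hence $g=-\Delta v_1$ solves the Orr-Sommerfeld equation
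\begin{equation}\label{eq:OS}
\pa_tg=\Delta g+mL_\kappa g,\qquad L_\kappa g=-i\kappa_3\sin(x_1+\varphi)(1+\Delta^{-1})g.
\end{equation}

To allow point sources, we study \eqref{eq:OS} in the space $H$ with norm $\|g\|_H^2=\sum_n(1+n^2)^{-5}|g_n|^2$. For $\kappa_3\neq0$, the operator $L_\kappa$ is bounded on $H$, depends continuously on $\kappa$, and is skew-adjoint up to a compact operator. Its spectrum off the imaginary axis therefore consists of isolated eigenvalues of finite multiplicity. Let $\sigma(\kappa)\geq0$ be the largest real part of the spectrum. It is upper semicontinuous and independent of $\varphi$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:spec}
\emph{(a)} $\sigma(0,0,\frac12)>0$.

\emph{(b)} Let $\kappa_3\neq0$, and let $\lambda>0$ not be the real part of an eigenvalue of $L_\kappa$. There are $c,m_0>0$ and a bounded Hermitian form $\cB$ on $H$ such that, on all fibers near $\kappa$, solutions of \eqref{eq:OS} satisfy
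\begin{equation}\label{eq:lyap}
\tfrac d{dt}\cB(g)\geq m\big(2\lambda\cB(g)+c\|g\|_H^2\big)\qquad\text{while }m\geq m_0.
\end{equation}
The same inequality, with $m=1$, holds for $\pa_tg=L_\kappa g$. If $\lambda>\sigma(\kappa)$, then $-\cB$ is coercive.
\end{lemma}

Fix $\epsilon_0\le\frac12$ with $2C_0\sqrt{\epsilon_0}\le\frac12\sigma(0,0,\frac12)$, and define
$$\cK=\{|\kappa_1|\le\tfrac12,\ |\kappa_3|\geq\epsilon_0,\ |\kappa'|\le2\},\qquad\sigma=\max_{\cK}\sigma(\kappa)>0,$$
$$\tau(t)=\mu(1-e^{-t}),\qquad E(t)=e^{\sigma\tau(t)},\qquad A=e^{\sigma\mu}.$$
The operator $L_\kappa/\kappa_3$ depends only on $\kappa_1$ and $|\kappa'|$. This is Squire's transformation, and it gives
\begin{equation}\label{eq:squire}
\sigma(\kappa)\le\sigma\,|\kappa_3|/|\kappa'|\qquad\text{on }\cK.
\end{equation}

The form $\mathcal Q(g)=\sum(1-|\xi|^{-2})|g_n|^2$ is conserved by $L_\kappa$. Hence, along \eqref{eq:OS}, $\frac12\frac d{dt}\mathcal Q=-\sum(|\xi|^2-1)|g_n|^2\le-\mathcal Q$. For $s\le t$, it follows that
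\begin{equation}\label{eq:Q}
\|g(t)\|\lesssim\|g(s)\|+\|g(t)\|_H\ \text{ on }\cK,\qquad\|g(t)\|\lesssim\|g(s)\|\ \text{ if }|\kappa'|\geq2.
\end{equation}
Note also that $\|g\|_H\lesssim\|v_1\|\lesssim\|g\|$ on $\cK$.

\begin{prop}\label{prop:upper}
$S_{K_a}$ is controlled by $E$, uniformly in $a\in[0,\mu]$. For each $\rho>0$ there is $c_\rho>0$ such that, on the fibers outside $\cK_\rho=\cK\cap\{|\kappa_2|\le\rho\}$, divergence-free solutions satisfy $\|v(t)\|\lessapprox A^{1-c_\rho}\|v(s)\|_{H^2}$.
\end{prop}
\begin{proof}
For $|\kappa_3|\le\epsilon_0$, Lemma \ref{lem:long} gives the growth factor $C\exp(\frac\sigma2\int m)$. On the other fibers, the energy identity gives $\|v(t)\|\le\|v(s)\|+\int_s^tm\|v_1\|$, so it suffices to bound $v_1$. For $|\kappa'|\geq2$ this is done in \eqref{eq:Q}.

On $\cK$ we use Lemma \ref{lem:spec}(b) with $\lambda=\sigma+\eta$ and a finite cover. This gives
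$$\|g(t)\|_H\le C_\eta\exp\Big((\sigma+\eta)\int_s^tm\Big)\|g(s)\|_H.$$
The times with $m<m_0$ contribute only a constant, since $L_\kappa$ is bounded and $\int m\le m_0$ over them. Now \eqref{eq:Q} and Lemma \ref{lem:upgrade} give the first claim. On $\cK\setminus\cK_\rho$, \eqref{eq:squire} allows us to replace $\sigma$ by $\sigma(1-\rho^2/4)^{1/2}$, which gives the second.
\end{proof}

We now show that every point stress is amplified at the maximal rate, and that the resulting stress is anisotropic. From now on, $Q$ denotes a real, symmetric, traceless matrix.

\begin{prop}\label{prop:lower}
The phase $\varphi$ can be chosen, independently of $\mu$, so that $v=v^Q(t)=S_K(t,0)D(Q\delta)$ satisfies
$$\int_{t_1}^{t_2}\!\!\int_{\R^3}(v_1^2-v_2^2)\,dx\,dt\gtrapprox A^2|Q|^2\qquad\text{for all }Q.$$
\end{prop}
\begin{proof}
We normalize $|Q|=1$. Then $\|v(t_1)\|_{H^2(\R^3)}\lessapprox1$.

\emph{Step 1: choice of the phase.} By \eqref{eq:squire}, the maximum $\sigma$ is attained at a point $(\kappa_1,0,k)$. Let $z$ be an eigenvalue there with $\operatorname{Re}z=\sigma$. A corresponding left eigenvector has the form $g\mapsto\int\ell(x_1+\varphi)g\,dx_1$, where $\ell\neq0$ is a Bloch function that satisfies
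$$z\ell=-ik\big(1+(\pa_1^2-k^2)^{-1}\big)(\ell\sin x_1).$$
Equivalently, $(\pa_1^2-k^2)((z+ik\sin x_1)\ell)=-ik\ell\sin x_1$. Since $z+ik\sin x_1$ does not vanish, $\ell$ is real analytic.

Moreover, $\ell$ is not a finite sum of exponentials. Indeed, if $\nu$ were the largest modulus of its frequencies, the right-hand side of the first equation would contain a frequency of modulus $\nu+1$, because $(\nu+1)^2+k^2\neq1$. Hence $\ell'$ and $\ell''+k^2\ell$ are nonzero analytic functions. We choose $\varphi$ so that neither vanishes at $\varphi$.

Let $e=(0,\sin\vartheta,\cos\vartheta)$ and $\kappa=\kappa_1e_1+ke$. On this fiber $\ell$ is still a left eigenvector, with eigenvalue $z\cos\vartheta$. The initial value of $g$ has Fourier transform
$$i\big(|\xi|^2(Q\xi)_1-\xi_1\,\xi\cdot Q\xi\big)=ik^2\xi_1(Q_{11}-e\cdot Qe)+ik(k^2-\xi_1^2)(Qe)_1.$$
In particular, $g(0)$ and $\Delta g(0)$ belong to $H$. Up to a constant factor, the pairing of $g(0)$ with $\ell$ is
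\begin{equation}\label{eq:pairing}
-k^2\ell'(\varphi)(Q_{11}-e\cdot Qe)+ik(\ell''+k^2\ell)(\varphi)(Qe)_1.
\end{equation}
The two terms have opposite parity in $e$. Thus \eqref{eq:pairing} vanishes for all $\vartheta$ only if $Q$ is a multiple of the identity. Since it is a trigonometric polynomial, it is nonzero for all small $\vartheta\neq0$.

\emph{Step 2: growth of $v_1$.} Fix $\eta\in(0,\sigma)$ and $Q$. Choose $\vartheta$ such that \eqref{eq:pairing} is nonzero and $\sigma\cos\vartheta>\sigma-\eta$. Apply Lemma \ref{lem:spec}(b) with some $\lambda\in(\sigma-\eta,\sigma\cos\vartheta)$.

We claim that $\cB(e^{\theta L_\kappa}g(0))>0$ for some $\theta>0$. Otherwise, the inviscid version of \eqref{eq:lyap} gives $\int_0^\infty e^{-2\lambda\theta}\|e^{\theta L_\kappa}g(0)\|_H^2d\theta<\infty$. This contradicts the growth of the pairing with $\ell$.

In the time variable $\tau$, equation \eqref{eq:OS} reads $\pa_\tau g=L_\kappa g+m^{-1}\Delta g$. The inviscid solution keeps $\Delta g\in H$, so at $\tau=\theta$ the two solutions differ by $O(1/\mu)$ in $H$. Therefore $\cB(g)\geq c>0$ at that time, for all large $\mu$ and all fibers and matrices near $(\kappa,Q)$. By \eqref{eq:lyap},
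$$\|v_1\|\gtrsim\|g\|_H\geq c_\eta e^{(\sigma-\eta)\mu}\qquad\text{while }m_0\le m(t)\le2m_0.$$
We integrate in $t$ and $\kappa$, and cover the unit sphere of matrices by finitely many such neighborhoods. This gives
\begin{equation}\label{eq:v1}
\int_{t_1}^{t_2}\!\!\int v_1^2\,dx\,dt\gtrapprox A^2.
\end{equation}

\emph{Step 3: smallness of $v_2$.} Cover $\cK$ by finitely many neighborhoods from Lemma \ref{lem:spec}(b), with values $\lambda\in(\sigma/4,\sigma/2)$ and a common $m_0$. Define $t_*$ by $m(t_*)=m_0$. We work on one fiber in $\cK$. We write $\mathcal O$ for terms bounded by $\mu^CA^{1/2}$ times the $H^2$ norm of $v(t_1)$ on this fiber.

For $t_1\le t\le t_*$, integration of \eqref{eq:lyap} gives
$$\int_{t_1}^tme^{-2\lambda\tau}\|g\|_H^2\lesssim e^{-2\lambda\tau(t)}\|g(t)\|_H^2+\|g(t_1)\|_H^2.$$
By the Cauchy-Schwarz inequality and \eqref{eq:Q}, we deduce $\int_{t_1}^tm\|v_1\|\lesssim\|v_1(t)\|+\mathcal O$.

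The component $v_2$ is forced only by $\pa_2p$, and $\|p\|\lesssim m\|v_1\|$ on $\cK$. Hence
$$\tfrac d{dt}\|v_2\|\le-\epsilon_0^2\|v_2\|+C|\kappa_2|m\|v_1\|.$$
For $t\le t_*$ this gives $\|v_2(t)\|\lesssim|\kappa_2|\|v_1(t)\|+\mathcal O$. For later times we integrate the same inequality from $t'\in[t_*-1,t_*]$, after which $m$ is bounded. We apply Young's inequality and average in $t'$. Altogether,
$$\|v_2\|_{L^2(t_1,t_2;\ell^2)}\le C|\kappa_2|\,\|v_1\|_{L^2(t_1,t_2;\ell^2)}+\mathcal O.$$
Choose $\rho=1/(2C)$. We use this bound on $\cK_\rho$ and Proposition \ref{prop:upper} on the other fibers. For some $c>0$ and large $\mu$, we obtain $\iint v_2^2\le\frac12\iint v_1^2+A^{2-c}$. Together with \eqref{eq:v1}, this proves the claim.
\end{proof}

\section{Transfer between consecutive scales}\label{sec:step}

We set
$$\Lambda=A^{1/100},\qquad P=\Lambda^{1/100},\qquad t_3=\Lambda^2t_1.$$
Let $\chi$ be a Schwartz function on $\R^2$ with compactly supported Fourier transform, $0\le\chi\le1$ and $\chi(0)=1$. Define
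$$\psi(x_h)=\mu\chi(x_h/P)\sin(x_1+\varphi),\qquad\psi_n=\Lambda^n\psi(\Lambda^n\,\cdot),\qquad W_n=e^{t\Delta}\psi_n\,e_3,\qquad W=\sum_{n\le0}W_n.$$
The frequencies of $\psi$ lie within $O(1/P)$ of $\pm e_1$. Therefore, for all $j\geq0$ and $t\geq0$,
\begin{equation}\label{eq:W}
\begin{gathered}
|\na^jW_0|\lesssim\mu e^{-t/2},\qquad\|W_0\|_{L^2(\R^2)}\lesssim\mu P,\\
|\na^j(W-W_0)|\lesssim\mu/\Lambda,\qquad|\na^j(W-\chi(x_h/P)K)|\lesssim\mu/P.
\end{gathered}
\end{equation}
We split $v=v^\flat+v^\sharp$ with a smooth Fourier cutoff in $\mu\xi_3$, so that $v^\flat$ has frequencies $|\xi_3|\le2/\mu$ and $v^\sharp$ has frequencies $|\xi_3|\geq1/\mu$.

\begin{lemma}\label{lem:W}
\emph{(a)} $S_W$ is controlled by $E$. On frequencies $|\xi_3|\le2/\mu$, it is controlled by $1$.

\emph{(b)} On frequencies $|\xi_3|\geq1/\mu$ and for $s\le t\le t_3$, the norms of $S_W(t,s)$ and $S_{W-W_0}(t,s)$ on $Y$ are at most $\exp(C\mu^2-(t-s)/(3\mu^2))$.

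\emph{(c)} For $t_1\le t\le t_2$, we have $\|S_W(t,0)D(Q\delta)-v^Q(t)\|\lessapprox P^{-1}A|Q|$.
\end{lemma}
\begin{proof}
(a) Let $M$ be the supremum of $\|S_W(t,s)\|E(s)/E(t)$ over $s\le t\le t_2$. We apply Lemma \ref{lem:loc} with $R=P^{1/2}$ and $B_y=\chi(y_h/P)K$. By Proposition \ref{prop:upper}, $M\lessapprox1+P^{-1/2}M$. Since $P$ is exponentially large, $M\lessapprox1$. For low frequencies, Lemma \ref{lem:long} gives the factor $C\mu^{1/2}e^{C\sqrt\mu}$. In both cases we conclude by Lemma \ref{lem:upgrade}.

(b) For both backgrounds, $\int_0^{t_3}\|B\|_{L^\infty}^2\lesssim\mu^2$. Since $\|\na v\|\geq\|v\|/\mu$, the energy estimate \eqref{eq:energy} gives the decay in $L^2$. The same estimate applies to $x_jv$, with the source found in the proof of Lemma \ref{lem:upgrade}. Smoothing then gives the bound in $Y$.

(c) The difference equals $-\int_0^tS_W(t,s)D((W-K)\odot v^Q(s))\,ds$, and $|\na^j(W-K)|\lesssim\mu P^{-1}(1+|x|)$. We apply (a), using $\|v^Q(s)\|_{H^{-3}_w}\lessapprox|Q|$ for $s\le t_1/2$ and $\|v^Q(s)\|_Y\lessapprox E(s)|Q|$ for $s\geq t_1/2$.
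\end{proof}

The profile reproduced at each scale is
$$\Phi_Q=S_W(t_1,0)D(Q\delta).$$
By Lemma \ref{lem:W}(c) and Proposition \ref{prop:lower}, $\|S_W(t,t_1)\Phi_Q\|\gtrapprox A|Q|$ for some $t\le t_2$. Together with Lemma \ref{lem:W}(a), this gives
\begin{equation}\label{eq:Phi}
|Q|\lessapprox\|\Phi_Q\|\le\|\Phi_Q\|_Y\lessapprox|Q|.
\end{equation}
Its strength will be kept between $\alpha_-=\Lambda^2A^{-2}$ and $\alpha_+=\Lambda^4A^{-2}$.

\begin{prop}\label{prop:step}
Let $\mu$ be large, and let $\|Z(t)\|_{H^2_{ul}}\le A^{-10}$ on $[t_1,t_3]$. Let $v(t_1)\in Y$ be divergence free, with $\alpha:=\|v(t_1)\|_Y\le\Lambda^5A^{-2}$. Then the solution of
\begin{equation}\label{eq:v}
\pa_tv=\Delta v-D\big((W+Z)\odot v+v\otimes v\big)
\end{equation}
exists on $[t_1,t_3]$ and satisfies $\|v(t)\|_Y\le PA\alpha$. The rescaled final state $v'=\Lambda v(t_3,\Lambda\,\cdot)$ has the following properties.
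\begin{enumerate}
\item[(i)] If $\alpha\le P\alpha_-$, then $\|v'\|_Y\le\alpha/2$.
\item[(ii)] There is a symmetric traceless matrix $Q'$, depending continuously on $v(t_1)$, such that the following holds. If $\|v(t_1)-\Phi_Q\|_Y\le|Q|/P$ and $\alpha_-\le|Q|\le\alpha_+$, then
$$\|v'-\Phi_{Q'}\|_Y\le\frac{|Q'|}P,\qquad P^{-2}\le\frac{|Q'|}{\Lambda^{-3}A^2|Q|^2}\le P^2.$$
\end{enumerate}
\end{prop}

By \eqref{eq:Phi}, the assumptions of (ii) imply $\alpha\le P|Q|\le\Lambda^5A^{-2}$.

\begin{proof}
We first take $Z=0$, and set $\beta=\alpha+A^2\alpha^2\le2\Lambda^5\alpha$.

\emph{Step 1: the interval $[t_1,t_2]$.} The quantity $A\alpha$ is exponentially small. By Lemma \ref{lem:W}(a), Duhamel's formula and a continuity argument,
\begin{equation}\label{eq:step1}
\|v(t)\|_Y\lessapprox\alpha E(t),\qquad\|v(t)-S_W(t,t_1)v(t_1)\|_Y\lessapprox\alpha^2E(t)^2.
\end{equation}
The low frequencies of the linear term are $\lessapprox\alpha$. Its high frequencies are at most $e^{-\mu^3/4}\alpha$ at time $t_2$, by Lemma \ref{lem:W}(b). Hence
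\begin{equation}\label{eq:low}
\sup_{t_1\le t\le t_2}\|v^\flat(t)\|_Y+\|v(t_2)\|_Y\lessapprox\beta.
\end{equation}

\emph{Step 2: the interval $[t_2,t_3]$.} Let $\tilde v(t,x)=\Lambda v(\Lambda^2t,\Lambda x)$, so that $v'=\tilde v(t_1)$. This rescaling changes the norm of $Y$ by a factor of at most $C\Lambda^{3/2}$ in either direction. It maps $W-W_0$ to $W$. It maps $W_0$ to $W_1$, which is $O(e^{-\mu^4})$ in $W^{2,\infty}$ for $t\geq\Lambda^{-2}t_2$. Since $E\lesssim1$ on $[0,t_1]$, Lemma \ref{lem:W}(a) and \eqref{eq:low} give $\|\tilde v\|_Y\lessapprox\Lambda^{3/2}\beta$ on $[\Lambda^{-2}t_2,t_1]$. In particular, $\|v\|_Y\lessapprox A\alpha$ on all of $[t_1,t_3]$.

On this interval the quadratic term contributes $\lessapprox\Lambda^3\beta^2$ to $v'$, which is $O(\Lambda^{-4}\beta)$. The contribution of $W_1$ is also $O(\Lambda^{-4}\beta)$, and so is that of $v^\sharp(t_2)$, by Lemma \ref{lem:W}(b).

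To compute the contribution of $v^\flat(t_2)$, we write the equation on $[t_1,t_2]$ as
$$\pa_tv^\flat=\Delta v^\flat-D\big((W-W_0)\odot v^\flat+G\big),\qquad G=W_0\odot v^\flat+(v\otimes v)^\flat.$$
With $G_\Lambda(s)=\Lambda^3G(s,\Lambda\,\cdot)$, Duhamel's formula gives, in $Y$,
\begin{equation}\label{eq:duh}
\begin{aligned}
v'={}&S_W(t_1,\Lambda^{-2}t_1)\big[\Lambda v^\flat(t_1,\Lambda\,\cdot)\big]\\
&-\Lambda^{-3}\int_{t_1}^{t_2}S_W(t_1,\Lambda^{-2}s)DG_\Lambda(s)\,ds+O(\Lambda^{-4}\beta).
\end{aligned}
\end{equation}

\emph{Step 3: the stress is a point source.} Hardy's inequality gives $\|w\|_{\dot H^{-1}}\lesssim\|xw\|$. Hence $\|\Lambda w(\Lambda\,\cdot)\|_{H^{-1}_w}\lesssim\Lambda^{-3/2}\|xw\|$, and the first term in \eqref{eq:duh} is $\lessapprox\Lambda^{-3/2}\alpha$.

For the second term, let $\|G\|_*=\|(1+|x|)G\|_{L^2_{x_3}L^1_{x_h}}$. By \eqref{eq:W} and the Cauchy-Schwarz inequality in $x_h$, $\|W_0\odot v^\flat\|_*\lesssim\mu P\|v^\flat\|_Y$. By Young's inequality in $x_3$, $\|(v\otimes v)^\flat\|_*\lessapprox\|v\|_Y^2$. Thus $\|G\|_*\lessapprox P\beta$. Moreover,
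$$\int(1+|x|)^{\frac14}|G|\,dx\lesssim\|G\|_*,\qquad\|xG_\Lambda\|_{L^2_{x_3}L^1_{x_h}}\le\Lambda^{-\frac12}\|G\|_*.$$
The space $H^2$ embeds in $C^{1/4}$ and in $L^2_{x_3}L^\infty_{x_h}$. By duality,
$$\Big\|G_\Lambda-\delta\int G\,dx\Big\|_{H^{-2}_w}\lesssim\Lambda^{-\frac14}\|G\|_*.$$
We may also replace $\Lambda^{-2}s$ by $0$ in the propagator. Indeed, \eqref{eq:lin} gives $\|(S_W(s',0)-I)D(Q\delta)\|_{H^{-5}_w}\lessapprox s'|Q|$ for $s'\le t_1$.

Define $Q'$ as the traceless part of $-\Lambda^{-3}\int_{t_1}^{t_2}\int G\,dx\,ds$. Since $D(I\delta)=0$, we have proved
\begin{equation}\label{eq:out}
|Q'|\lessapprox P\Lambda^{-3}\beta,\qquad\|v'-\Phi_{Q'}\|_Y\lessapprox\Lambda^{-\frac32}\alpha+P\Lambda^{-\frac{13}4}\beta.
\end{equation}

\emph{Step 4: conclusion.} In case (i), $\beta\le2P\Lambda^2\alpha$. Then \eqref{eq:Phi} and \eqref{eq:out} give $\|v'\|_Y\lessapprox P^2\Lambda^{-1}\alpha$, as required.

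In case (ii), $\beta\lessapprox A^2|Q|^2$. By \eqref{eq:step1} and Lemma \ref{lem:W}, $\|v-v^Q\|\lessapprox P^{-1}A|Q|$ on $[t_1,t_2]$. Since $W_0$ is vertical, it does not contribute to $G_{11}$ or $G_{22}$. Therefore, by Proposition \ref{prop:lower},
$$Q'_{22}-Q'_{11}=\Lambda^{-3}\int_{t_1}^{t_2}\!\!\int(v_1^2-v_2^2)\,dx\,dt\gtrapprox\Lambda^{-3}A^2|Q|^2\geq\Lambda^{-1}|Q|.$$
Together with \eqref{eq:out}, this gives both bounds on $|Q'|$, and
$$\|v'-\Phi_{Q'}\|_Y\lessapprox\big(\Lambda^{-\frac12}+P\Lambda^{-\frac14}\big)|Q'|.$$
The factor on the right is exponentially smaller than $1/P$, which proves (ii).

Finally, for general $Z$ we have $\|Z\odot v\|_Y\lesssim A^{-10}\|v\|_Y$. By the estimates of Steps 1 and 2, this term changes $v$ and $v'$ by at most $A^{-5}\alpha$ in $Y$. All the conclusions persist, with the same $Q'$.
\end{proof}

\section{Symmetry breaking}\label{sec:break}

We now twist the flows of the previous section along the axis. Given $n_*\geq0$, set
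$$f(x)=\sum_{n\geq n_*}\psi_n(\mathcal R_{-x_3}x_h),\qquad u_0=f\h+u_{\rm reg},\qquad W^*=\sum_{n\geq n_*}W_n.$$
Then $f$ is helical and satisfies \eqref{eq:data}. Let $s_n=\Lambda^{-2n}t_1$. By the \emph{$n$-th rescaling} we mean $u\mapsto\Lambda^{-n}u(\Lambda^{-2n}t,\Lambda^{-n}x)$. It maps $[s_n,s_{n-1}]$ to $[t_1,t_3]$, and $W^*$ to $W^{(n)}=\sum_{j\geq n_*-n}W_j$. For $t\geq t_1$ and $n\geq n_*$,
\begin{equation}\label{eq:Wn}
\|W^{(n)}-W\|_{W^{k,\infty}}\le C_k\big(e^{-\Lambda}+\mu\Lambda^{n_*-n-1}\big).
\end{equation}

On $\R^2\times\Lambda^n\T$ we have $\|S_{W^{(n)}}(t_3,t_1)\|\lessapprox1$, uniformly in $n\geq n_*$ and in $n_*$. Indeed, on $[t_1,t_2]$ we use Lemmas \ref{lem:long} and \ref{lem:upgrade} for $|\xi_3|\le1/\mu$, and \eqref{eq:energy} for $|\xi_3|\geq1/\mu$, as in Lemma \ref{lem:W}. On $[t_2,t_3]$ we use \eqref{eq:energy} and $\int\|W^{(n)}\|_{L^\infty}^2\lesssim1$.

We fix $\mu$ so large that Proposition \ref{prop:step} holds, $\Lambda^7/A$ is much smaller than $\eps$, and
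\begin{equation}\label{eq:window}
\|S_{W^{(n)}}(t_3,t_1)\|\le\tfrac12\Lambda^{\frac14}.
\end{equation}
Since $\|\psi_n\|_{L^p}=\Lambda^{n(1-2/p)}\|\psi\|_{L^p}$, we can then fix $n_*$ so that $\|f\h\|_{L^p}\le\eps$. From now on, constants may depend on $\mu$ and $u_0$.

We have $|u_0-W^*(0)|\lesssim1+|x_3|/r$. Applying the heat kernel, we find for $t\le1$
\begin{equation}\label{eq:straight}
|\na^j(U^0-W^*)|\lesssim t^{-\frac j2}\big(1+|x_3|/\sqrt t\big).
\end{equation}
By symmetry, the same comparison holds near every height, with a rotated copy of $W^*$.

We use the scale-invariant norms
$$|g|_t=\sum_{j\le2}t^{\frac j2-\frac14}\|\na^jg\|.$$
For $t\le1$ they satisfy $\sqrt t\|g\|_{L^\infty}\lesssim|g|_t$ and $\sqrt t\,|g\tilde g|_t\lesssim|g|_t|\tilde g|_t$.

\begin{lemma}\label{lem:stable}
The solution $U$ of Theorem \ref{thm:wp} satisfies $|U-U^0|_t\lesssim t^{1/4}$ for $t\le1$, and \eqref{eq:linstab} holds. If $Z$ solves $\pa_tZ=\Delta Z-D(U\odot Z+G)+G'$ on $\R^2\times\T$, with zero data at a time $s\geq0$, then
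\begin{equation}\label{eq:Z}
|Z(t)|_t\lesssim\sup_{s<t'\le t}\big(\sqrt{t'}\,|G|_{t'}+t'|G'|_{t'}\big),\qquad t\le1.
\end{equation}
\end{lemma}
\begin{proof}
Let $B$ be any field with $|B-U^0|_t\lesssim t^{1/4}$. We apply Lemma \ref{lem:loc} to its $n$-th rescaling on $[t_1,t_3]$, taking for $B_y$ the rotated copies of $W^{(n)}$. The integral in that lemma is bounded independently of $n$. For fixed $R$, \eqref{eq:straight} shows that $\epsilon\to0$ as $n\to\infty$. We choose first $R$ and then $n$ large. By \eqref{eq:window}, $\|S_B(s_{n-1},s_n)\|\le\Lambda^{1/4}$ for all large $n$. Together with \eqref{eq:energy}, this gives $\|S_B(t,s)\|\lesssim(t/s)^{1/8}$.

If the right-hand side of \eqref{eq:Z} equals $1$, then $\|DG\|+\|G'\|\lesssim t^{-3/4}$. Duhamel's formula with background $B$ gives $\|Z\|\lesssim t^{1/4}$, and parabolic smoothing on $[t/2,t]$ bounds the derivatives. This proves \eqref{eq:Z} with $B$ in place of $U$.

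Take first $B=U^0$. By \eqref{eq:residual}, $t|U^0\cdot\na U^0|_t\lesssim t^{1/4}$. By \eqref{eq:Z}, Picard iteration produces, for short times, a helical solution $u$ of \eqref{eq:mild} with $|u-U^0|_t\lesssim t^{1/4}$. It satisfies \eqref{eq:class}, because
\begin{equation}\label{eq:L4}
t^{\frac14}\|g\|_{L^4}\lesssim t^{\frac18}|g|_t.
\end{equation}
Hence it equals $U$, and we may take $B=U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
\emph{Step 1: decomposition.} For $v\in Y$, let $\bar v=\sum_{j\in\Z}v(\cdot+2\pi je_3)$. The sum converges in $H^2(\R^2\times\T)$ thanks to the weight, and periodization commutes with $\Delta$ and $D$. Thus $u=U+\bar v+Z$ solves \eqref{eq:NS} provided that
\begin{align}
\pa_tv&=\Delta v-D\big((W^*+Z)\odot v+v\otimes v\big)&&\text{on }\R^3,\label{eq:sys1}\\
\pa_tZ&=\Delta Z-D\big(U\odot Z+Z\otimes Z+G\big)&&\text{on }\R^2\times\T,\label{eq:sys2}
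\end{align}
where
$$G=(U-W^*)\odot\bar v+\bar v\otimes\bar v-\overline{v\otimes v}.$$
Starting at a positive time, this system is locally well posed in $Y\times H^2$.

Set $[v]_t=|v|_t+t^{-1/2}|xv|_t$, with norms taken on $\R^3$. On the slab $|x_3|\le\pi$, the Cauchy-Schwarz inequality in $j$ gives $|\bar v-v|_t\lesssim\sqrt t\,[v]_t$. By \eqref{eq:straight} and Lemma \ref{lem:stable}, it follows that
$$\sqrt t\,|G|_t\lesssim t^{\frac14}[v]_t(1+[v]_t).$$

Suppose that $Z$ has zero data and that $[v]_t\le C_1$. Here $C_1=C_1(\mu)$ is a bound for $[v]_t$ that is valid on $[s_n,s_{n-1}]$ whenever the $n$-th rescaling of $v$ has norm at most $1$ in $Y$. By \eqref{eq:Z} and a continuity argument,
\begin{equation}\label{eq:Zsmall}
|Z(t)|_t\lesssim\sup_{s\le t}s^{\frac14}[v]_s\lesssim t^{\frac14}\qquad\text{for }t\le s_{n_0},
\end{equation}
if $n_0$ is large. We fix $n_0$ so large that, for $n>n_0$, the $n$-th rescaling of $W^*+Z$ is within $\frac12A^{-10}$ of $W$ in $H^2_{ul}$. This is possible by \eqref{eq:Wn} and \eqref{eq:Zsmall}.

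Let $v_n=\Lambda^{-n}v(s_n,\Lambda^{-n}\,\cdot)$. A continuity argument now shows that Proposition \ref{prop:step} applies to \eqref{eq:sys1} on the successive intervals $[s_n,s_{n-1}]$, $n>n_0$, as long as $\|v_n\|_Y\le\Lambda^5A^{-2}$. It maps $v_n$ to $v_{n-1}$.

\emph{Step 2: shooting.} Let $N>M>n_0$, and fix a matrix $Q_*$ with $|Q_*|=1$. For $\alpha\in[\alpha_-,\alpha_+]$, we start the system at time $s_N$ with
$$Z=0,\qquad v_N=\Phi_{Q_N},\qquad Q_N=\alpha Q_*.$$
As long as $|Q_n|\in[\alpha_-,\alpha_+]$, Proposition \ref{prop:step}(ii) defines $Q_{n-1}$, continuously in $\alpha$, with $\|v_{n-1}-\Phi_{Q_{n-1}}\|_Y\le|Q_{n-1}|/P$. Moreover,
$$|Q_n|=\alpha_-\ \Rightarrow\ |Q_{n-1}|\le P^2\Lambda^{-1}\alpha_-<\alpha_-,\qquad|Q_n|=\alpha_+\ \Rightarrow\ |Q_{n-1}|\geq P^{-2}\Lambda\alpha_+>\alpha_+.$$
By the intermediate value theorem there are nested closed intervals $I_N\supset\dots\supset I_M$ such that $|Q_n|$ maps $I_n$ onto $[\alpha_-,\alpha_+]$. We choose $\alpha\in I_M$ with $|Q_M|=\alpha_-$. From the index $M$ on, Proposition \ref{prop:step}(i) applies.

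The solution therefore exists on $[s_N,s_{n_0}]$ and satisfies \eqref{eq:Zsmall}. In view of \eqref{eq:Phi}, it also satisfies
\begin{equation}\label{eq:orbit}
\begin{gathered}
{}[v]_t\lesssim\min\{1,2^{n-M}\}\quad\text{for }t\in[s_n,s_{n-1}],\\
\|v(s_n)\|\gtrsim s_n^{1/4}\quad\text{for }M\le n\le N.
\end{gathered}
\end{equation}
All constants are independent of $N$ and $M$.

\emph{Step 3: the limit $N\to\infty$.} On compact subintervals of $(0,s_{n_0}]$, the pairs $(v,Z)$ are bounded in $Y\times H^2$, and their time derivatives are bounded in $L^2$. Along a subsequence, $v$ converges in $L^2$ and $Z$ in $L^2_{loc}$, locally uniformly in time. The limit satisfies \eqref{eq:Zsmall} and \eqref{eq:orbit}, and $u=U+\bar v+Z$ is an $H^2$ solution of \eqref{eq:NS} on $(0,s_{n_0}]$. It is therefore smooth there.

Since $|u-U^0|_t\lesssim1$, we have $\|u-U^0\|\to0$ as $t\to0^+$, and $\|u\otimes u\|\lesssim t^{-1/2}$. Hence $u$ solves \eqref{eq:mild}, and \eqref{eq:L4} gives the limit in \eqref{eq:class}. Both $Z$ and $\bar v-v$ are $O(t^{1/2})$ in $L^2(|x_3|\le\pi)$, and so is $v$ in $L^2(|x_3|\geq\pi)$. Thus \eqref{eq:orbit} yields
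\begin{equation}\label{eq:different}
\|u(s_n)-U(s_n)\|\gtrsim s_n^{1/4}\qquad\text{for all large }n.
\end{equation}

\emph{Step 4: global existence.} By \eqref{eq:Zsmall} and \eqref{eq:orbit}, $u(s_{n_0})\to U(s_{n_0})$ in $H^2$ as $M\to\infty$. On $\R^2\times\T$, the enstrophy $\mathcal E=\|\na u\|^2$ satisfies
$$\mathcal E'\le C\mathcal E^2(1+\mathcal E),\qquad\int_t^{t'}\mathcal E\le\tfrac12\|u(t)\|^2.$$
The first bound follows from the Gagliardo-Nirenberg inequalities, in two dimensions for the vertical mean and in three for the remainder. Consequently, a solution is global once $\mathcal E(t)\exp(C\|u(t)\|^2)<1$ at some time. The solution $U$ satisfies this condition at some time $T\geq1$, because its enstrophy is integrable on $[1,\infty)$. By continuous dependence on $[s_{n_0},T]$, so does $u$ if $M$ is large.

\emph{Step 5: properties of the solution.} The first two bounds in \eqref{eq:bounds} follow from $|u-U|_t\lesssim1$. For the third, Proposition \ref{prop:step} gives $\sqrt t\|v\|_{L^\infty}\le C\Lambda^7/A$, with an absolute constant $C$. The contributions of $\bar v-v$, of $Z$, and of the times in $[s_{n_0},1]$ tend to zero as $M\to\infty$.

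For the last bound, set $w=u-U^0$. By \eqref{eq:residual},
$$\|u\cdot\na u\|_{L^{4/3}}\lesssim t^{-\frac14}+\|u\|_{L^4}\|\na w\|+\|w\|\,\|\na U^0\|_{L^4}\lesssim t^{-\frac12}.$$
Hence $\|\na w\|_{L^{4/3}}\lesssim\int_0^t(t-s)^{-1/2}s^{-1/2}ds\lesssim1$.

By \eqref{eq:different} and Theorem \ref{thm:wp}, $u$ is not helical. Its images under the screw motions are solutions with the same datum and the same bounds. If $u(t)$ were helical at some $t>0$, they would all coincide with $u$, by forward and backward uniqueness of strong solutions \cite{BT}. This is a contradiction. Finally, the screw motions that fix $u$ form a proper closed subgroup of $\T$, which is finite. Therefore $u$ has infinitely many distinct images. The bound \eqref{eq:linstab} was proved in Lemma \ref{lem:stable}.
\end{proof}

\appendix
\section{Spectral properties of the Kolmogorov flow}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
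(a) This instability is classical, and we include a short argument. Take $\varphi=0$ and $\kappa=(0,0,\frac12)$. Then
$$(L_\kappa g)_n=\tfrac14(b_{n+1}g_{n+1}-b_{n-1}g_{n-1}),\qquad b_n=1-(n^2+\tfrac14)^{-1}.$$
Here $b_0=-3$, $b_{\pm1}=\frac15$, $b_{\pm2}=\frac{13}{17}$, and $b_n>0$ for $n\neq0$. Pass to the variables $|b_n|^{1/2}g_n$ and separate the index $n=0$. The operator becomes
$$\begin{pmatrix}0&d^T\\ d&\mathcal S\end{pmatrix},$$
with $\mathcal S$ real and skew-symmetric, $\|d\|^2=\frac3{40}$, and $\|\mathcal Sd\|^2=\frac{13}{1360}\|d\|^2<\|d\|^4$.

A number $z>0$ is an eigenvalue if $z=\langle d,(z-\mathcal S)^{-1}d\rangle$, that is, if $\langle d,(z^2-\mathcal S^2)^{-1}d\rangle=1$. The last expression is continuous and tends to $0$ as $z\to\infty$. By Jensen's inequality it is at least $\|d\|^4/(z^2\|d\|^2+\|\mathcal Sd\|^2)$, which exceeds $1$ for small $z$. Hence there is a positive eigenvalue.

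(b) Let $\mathcal L=L_\kappa-\lambda$. Let $\Pi_\pm$ be its spectral projections onto the right and left half-planes; $\Pi_+$ has finite rank. Define the Lyapunov form
$$\cB_0(g)=2\lambda\int_0^\infty\big(\|e^{-\theta\mathcal L}\Pi_+g\|_H^2-\|e^{\theta\mathcal L}\Pi_-g\|_H^2\big)\,d\theta.$$
Along $\pa_tg=L_\kappa g$,
$$\tfrac d{dt}\cB_0(g)-2\lambda\cB_0(g)=2\lambda\big(\|\Pi_+g\|_H^2+\|\Pi_-g\|_H^2\big)\geq\lambda\|g\|_H^2.$$
If $\lambda>\sigma(\kappa)$, then $\Pi_+=0$, and $-\cB_0$ is coercive because $\mathcal L$ is bounded.

The operator $e^{\theta L_\kappa}$ is unitary up to a compact operator, and the integral converges in norm. Hence $\cB_0(g)+\|g\|_H^2$ is a compact form. We approximate it in norm by a form that involves only finitely many coordinates $g_n$, and let $\cB$ be the resulting approximation of $\cB_0$. The differential inequality and the coercivity persist with smaller constants, also on nearby fibers.

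It remains to add the viscous term of \eqref{eq:OS}. Its contribution to the derivative of $-\|g\|_H^2$ is nonnegative. Its contribution to the derivative of the finite part is $O(\|g\|_H^2)$, which is absorbed when $m\geq m_0$ and $m_0$ is large.
\end{proof}

\end{document}
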